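\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\ls}{\lesssim}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

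\begin{document}

\title[Lipschitz stability of Laplacians]{Lipschitz stability of Laplacians\\ under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplacian of a compact $\RCD(K,N)$ space is a Lipschitz function of the space, in the norm resolvent sense and with respect to the metric-measure closeness of Burago, Ivanov and Kurylev. The constant depends only on $N$, and arbitrary collapse is allowed. This gives optimal linear stability estimates for eigenfunctions, heat semigroups, and all eigenvalues at once.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is the work \cite{BIK} of Burago, Ivanov and Kurylev. They compare two metric-measure spaces whose distances agree up to an additive error $\ep$ and whose measures agree up to a relative error $\de$. For operators defined by averaging over balls of radius $\rho$, they show that low eigenvalues agree up to a relative error $O(\de+\ep/\rho)$. This estimate degenerates as $\rho\to0$, so it says nothing about the Laplacian itself. We prove that under a lower Ricci curvature bound the Laplacian obeys the same estimate, with the wavelength in place of $\rho$. Moreover the estimate holds for the whole operator and not only for its spectrum.

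We work with $\RCD(-\kappa,N)$ spaces, where $\kappa\ge0$ and $N\ge2$ is an integer. Among them are closed manifolds of dimension at most $N$ with $\operatorname{Ric}\ge-\kappa$, their collapsed limits, and finite-dimensional Alexandrov spaces. Except for limits of rescalings, all spaces are compact, have more than one point, and carry finite measures of full support. We write $\Delta_X\le0$ for the Laplacian of $X=(X,d_X,\mu_X)$, and $0=\la_1(X)<\la_2(X)\le\dots$ for the eigenvalues of $-\Delta_X$.

\begin{definition}\label{d:coupling}
An \emph{$(\ep,\de)$-coupling} of $X$ and $Y$ is a measure $\ga$ on $X\times Y$ whose marginals satisfy $e^{-\de}\mu_X\le\ga_X\le\mu_X$ and $e^{-\de}\mu_Y\le\ga_Y\le\mu_Y$, and such that
$$
|d_X(x_1,x_2)-d_Y(y_1,y_2)|\le2\ep\qquad\text{for all }(x_1,y_1),(x_2,y_2)\in\supp\ga .
$$
Its \emph{transport operators} $T\colon L^2(X)\to L^2(Y)$ and $T'\colon L^2(Y)\to L^2(X)$ are the conditional expectations with respect to $\ga$.
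\end{definition}

Such a coupling exists exactly when $X$ and $Y$ are $(\ep,\de)$-close in the sense of \cite{BIK}, see Corollary~4.7 there. Measured Gromov--Hausdorff convergence implies $(\ep,\de)$-closeness with $\ep,\de\to0$ \cite[Proposition 4.5]{BIK}. The operator $T$ is the map $T_{XY}$ of \cite[Section 6]{BIK}.

\begin{theorem}\label{t:main}
For every $N$ there is $C=C(N)$ with the following property. Let $\ga$ be an $(\ep,\de)$-coupling of $\RCD(-\kappa,N)$ spaces $X$ and $Y$, where $\de\le1$. Then for every $\rho>0$ with $\kappa\rho^2\le1$,
\be\label{e:main}
\bigl\|(1-\rho^2\Delta_Y)^{-1}T-T(1-\rho^2\Delta_X)^{-1}\bigr\|_{L^2(X)\to L^2(Y)}\le C\Bigl(\de+\frac\ep\rho\Bigr).
\ee
\end{theorem}

The consequence for eigenvalues is best stated in terms of the \emph{wavelengths} $\ell_k(X)=(\la_k(X)+\kappa)^{-1/2}$.

\begin{theorem}\label{t:eigen}
If $\RCD(-\kappa,N)$ spaces $X$ and $Y$ are $(\ep,\de)$-close, then
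$$
\ell_k(Y)\ge(1-C\de)\,\ell_k(X)-C\ep
$$
for all $k\ge2$, where $C=C(N)$. In particular, for $\de=0$,
$$
\sup_{k\ge2}|\ell_k(X)-\ell_k(Y)|\le C\ep .
$$
\end{theorem}

\begin{corollary}\label{c:functions}
Let $X$, $Y$ and $\ga$ be as in Theorem \ref{t:main}.

1. If $\kappa t\le1$, then $\|e^{t\Delta_Y}T-Te^{t\Delta_X}\|\le C(\de+\ep/\sqrt t)$.

2. Let $u$ be a unit eigenfunction of $-\Delta_X$ with eigenvalue $\la$. Let $0<s\le\la+\kappa$, and let $\Pi$ be the spectral projection of $-\Delta_Y$ for $[\la-s,\la+s]$. Then
$$
\|Tu-\Pi Tu\|_{L^2(Y)}\le C\,\frac{\la+\kappa}s\,\bigl(\de+\ep\sqrt{\la+\kappa}\bigr).
$$
\end{corollary}

Let us comment on the hypotheses. There is no assumption on diameter, volume, boundary or singularities, and $X$ and $Y$ may have different dimensions. The linear rate is optimal in both $\ep$ and $\de$. The curvature bound is needed on both spaces, and the constant in \eqref{e:main} must grow at least like $\sqrt N$. Our proof uses compactness, so it gives no explicit value of $C(N)$. We do not treat the Gromov--Prokhorov distance, in which the error of the measure is additive.

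Continuity of eigenvalues under a lower Ricci bound was conjectured by Fukaya \cite{Fu} and proved by Cheeger and Colding \cite{CC}. Gigli, Mondino and Savar\'e \cite{GMS} extended it to $\RCD$ spaces. These theorems give no rate, and Theorems \ref{t:main} and \ref{t:eigen} are their sharp quantitative form in finite dimension. The closest quantitative results that we know of are \cite[Theorem 5.4]{BIK} and its recent development by Divol \cite{Di}, both for a fixed averaging radius. There are also estimates for graphs approximating a given space, see \cite{BIK14,BM,In}. Comparison of operators on different Hilbert spaces through an inequality like \eqref{e:main} is due to Post \cite{Po}.

The difficulty is that the Laplacian is defined at scales below $\ep$, where $X$ and $Y$ are unrelated. What one can transfer from $X$ to $Y$ with error $O(\ep)$ is a solution of the Hamilton--Jacobi equation, since the Hopf--Lax formula involves only distances. Two obstacles remain. First, such solutions develop shocks and leave the domain of the Laplacian. We remove the shocks by restarting the flow on small sets, so that an average point is restarted a bounded number of times. Second, every scale between $\ep$ and $\rho$ may contribute an error of order $\ep$. We show that these errors are square summable, by a Korn-type estimate at the scales where the space is nearly Euclidean.

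Several ingredients have precedents. Laplacian upper bounds propagate along the Hopf--Lax flow \cite{MS}. Viscous approximation on $\RCD$ spaces is used in \cite{GT}, and Kantorovich potentials are regularized by an obstacle problem in \cite{GM}. Our grouping of scales is a corona decomposition in the spirit of \cite{DS}, built from Cheeger--Colding splitting maps. For Ahlfors regular $\RCD$ spaces a related structure theorem is proved in \cite{HVV}.

\subsection*{Structure of the paper}
Section \ref{s:prelim} lists the facts about $\RCD$ spaces that we use, and Section \ref{s:examples} shows that the results are sharp. The restarted flow is built in Section \ref{s:flow} and applied at a single scale in Section \ref{s:single}. Section \ref{s:trees} contains the corona decomposition and Section \ref{s:korn} the Korn-type estimate. The results stated above are deduced in Section \ref{s:proof}.

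\section{Preliminaries}\label{s:prelim}

After rescaling we deal with $\RCD(-1,N)$ spaces and scales $r\le1$. We write $\Gamma(u,w)=\langle\nabla u,\nabla w\rangle$, $\Gamma(u)=|\nabla u|^2$, $P_t=e^{t\Delta}$ and $J=(1-\Delta)^{-1}$, on whichever space the argument lives. The pointwise slope is denoted by $\lip$ and the $L^2$ norm by $\|\cdot\|$. We put
$$
[u]_r=\|u\|+r^2\|\Delta u\|,\qquad [u]=[u]_1 .
$$
Constants in $\ls$ and $O(\cdot)$ depend only on $N$ and on the parameter $A$ introduced below. Constants $C_\zeta$ may also depend on $\zeta$, while constants $C_N$ depend on $N$ alone.

\subsection{Calculus}
An $\RCD(-1,N)$ space is geodesic. On balls of bounded radius it is doubling and satisfies the $L^1$ and $L^2$ Poincar\'e inequalities, with the same ball on both sides \cite{Ra,HaK}. Sobolev functions with bounded gradient are Lipschitz, and for Lipschitz $u$ one has, at every point,
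\be\label{e:BE}
\lip P_tu\le e^tP_t|\nabla u| ,
\ee
see \cite{AGS2,Sa}. The heat kernel and its gradient satisfy Gaussian upper bounds \cite{JLZ}. We use two standard consequences. The first is
\be\label{e:interp}
\Lip u\ls r^{-1}\|u\|_\infty+r\|\Delta u\|_\infty\qquad(r\le1).
\ee
The second is that, for $r\le1$, $s\le1$ and $u=P_{s^2r^2}b$,
\be\label{e:localsup}
\int\sup_{B_{200r}(x)}\bigl(|u|+r|\nabla u|+r^2|\Delta u|+r^3|\nabla\Delta u|\bigr)^2\,d\mu(x)\le C(N,s)\|b\|^2 .
\ee

Functions in $D(\Delta)$ have Hessians \cite{G2}, with
\be\label{e:hess}
\|\nabla^2u\|^2\le\|\Delta u\|^2+\|\nabla u\|^2 .
\ee
If $u,w\in D(\Delta)$ are Lipschitz, then $|\nabla u|$ and $\Gamma(u,w)$ belong to $W^{1,2}$, with $|\nabla|\nabla u||\le|\nabla^2u|$ and $|\nabla\Gamma(u,w)|\le|\nabla^2u||\nabla w|+|\nabla u||\nabla^2w|$. If also $\Delta u\in W^{1,2}$, Bochner's inequality gives
\be\label{e:bochner}
\tfrac12\int\Gamma(g,\Gamma(u))\,d\mu\le\int g\,\bigl(\Gamma(u)-\Gamma(u,\Delta u)\bigr)\,d\mu\qquad(0\le g\in W^{1,2}).
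\ee

\begin{definition}
A function $u$ is an \emph{$A$-atom at $(x,r)$} if it is supported in $B_{Ar}(x)$ and
$$
|u|+r|\nabla u|+r^2|\Delta u|\le A,\qquad r^3\|\nabla\Delta u\|\le A\,\mu(B_r(x))^{1/2}.
$$
\end{definition}

For fixed $a<b$ there are atoms with values in $[0,1]$ that equal $1$ on $B_{ar}(x)$ and are supported in $B_{br}(x)$. As in \cite[Lemma 3.1]{MN}, one applies $P_t$, with $t/r^2$ small, to a Lipschitz bump and composes the result with a smooth function. The bound on $\nabla\Delta$ follows from \eqref{e:localsup} and \eqref{e:hess}. By \emph{cutoffs} we always mean such atoms. By \eqref{e:hess}, the product of a cutoff and a function satisfying the bounds of an atom on a larger ball is an atom.

\subsection{Limits}\label{ss:limits}
A sequence of pointed $\RCD(-1,N)$ spaces with normalized measures has a convergent subsequence. Functions bounded in $W^{1,2}$ on balls then subconverge strongly in $L^2$ on smaller balls. If their Laplacians are bounded in $L^2$, the convergence is locally strong in $W^{1,2}$ and the Laplacians converge weakly \cite{GMS,AH}.

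Let $(X_i,x_i)$ be $\RCD(-\kappa_i,N)$ spaces with $\kappa_i\to0$. We need two facts about splitting.
\begin{enumerate}
\item[(S1)] Let $\Phi^i\colon B_{R_i}(x_i)\to\R^n$ be harmonic and uniformly Lipschitz, with $R_i\to\infty$ and $\Phi^i(x_i)=0$. Suppose that $\fint_{B_s(x_i)}|\Gamma(\Phi^i_j,\Phi^i_k)-\de_{jk}|\to0$ for all $s\ge1$ and all $j,k$. Then a subsequence of the spaces converges to a metric-measure product $\R^n\times Z$, and $\Phi^i$ converges to the projection onto $\R^n$. Here $n\le N$, and $Z$ is a point if $n=N$. This follows from the previous paragraph and the splitting theorem \cite{G1}, in the form \cite[Lemma 1.21]{ABS}.
\item[(S2)] If $X_i$ converges to some $\R^n\times Z$, then there are harmonic $C_N$-Lipschitz maps $\Phi^i\colon B_{100}(x_i)\to\R^n$ for which the averages of $|\Gamma(\Phi^i_j,\Phi^i_k)-\de_{jk}|$ and $|\nabla^2\Phi^i|^2$ over $B_{100}(x_i)$ tend to zero \cite[Section 1.3]{BPS}.
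\end{enumerate}

\subsection{Couplings}
In this subsection and in Sections \ref{s:flow}--\ref{s:proof}, $\ga$ is an $(\ep,\de)$-coupling of $\RCD(-1,N)$ spaces with $0<\ep\le1$ and $\de\le\ep$. Points $x$ and $y$ are \emph{related} if $(x,y)\in S:=\supp\ga$. Every point of either space is related to some point of the other. By doubling, balls of radius $r\in[\ep,1]$ about related points have comparable measures.

We regard functions on $X$ and on $Y$ as functions on $X\times Y$. An integral or an $L^2$ norm with no measure indicated refers to $(d\mu_Y/d\ga_Y)\,\ga$. This measure has marginal $\mu_Y$ on $Y$, and its marginal on $X$ is within a factor $e^{\pm\de}$ of $\mu_X$.

\begin{lemma}\label{l:sharp}
For $u\in W^{1,2}(X)$ there is $u^\sharp\in W^{1,2}(Y)$ with
$$
\|u^\sharp-u\|\ls\ep\|\nabla u\|,\qquad\|\nabla u^\sharp\|\ls\|\nabla u\|,\qquad\|u^\sharp\|_\infty\le\|u\|_\infty .
$$
It vanishes at points related to points at distance more than $10\ep$ from $\supp u$. Moreover $\|Tu-u\|\ls\ep\|\nabla u\|$.
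\end{lemma}

\begin{proof}
Take a maximal $\ep$-separated set $\{y_i\}$ in $Y$, related points $x_i$, and a partition of unity by $C\ep^{-1}$-Lipschitz functions $\chi_i$ supported in $B_{2\ep}(y_i)$. Put $u^\sharp=\sum\chi_i\fint_{B_\ep(x_i)}u\,d\mu_X$. The bounds follow from the Poincar\'e inequality on the balls $B_{10\ep}(x_i)$, which have bounded overlap. The last claim holds because $Tu$ is the orthogonal projection of $u$ to $L^2(Y)$.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{Circles}
Changing the length of the unit circle by $\ep$ changes $\ell_2$ by a quantity of order $\ep$. Multiplying its measure by $1+\de\cos2x$ changes $\ell_2$ by a quantity of order $\de$. So the rate in Theorem \ref{t:eigen}, and hence in Theorem \ref{t:main}, is optimal.

Now give the circle a density that alternates between $1/2$ and $3/2$ on arcs of length about $\ep$. The result is $(C\ep,0)$-close to the unit circle. As $\ep\to0$, its eigenvalues tend to those of the unit circle times the harmonic mean of the density, which is $3/4$. Thus a curvature bound on only one of the spaces is not enough.

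\subsection{Dependence on the dimension}
Let $X$ be the flat torus with coordinates $x\in\R/2\pi\Z$ and $z_j\in\R/2\pi r_j\Z$, where $r_j=2^{-j}$ and $1\le j\le n$, with normalized volume. Let $Y$ be the same torus with the density
$$
p=\prod_j\bigl(1+\ep r_j^{-1}\cos(x/r_j)\cos(z_j/r_j)\bigr).
$$
If $\ep$ is small in terms of $n$, both spaces are $\RCD(-1,n+2)$. The map that fixes $x$ and sends $z_j$ to $z_j+\ep\cos(x/r_j)\sin(z_j/r_j)$ pushes $\mu_Y$ to $\mu_X$. It changes the square of a distance $d$ by at most
$$
C\ep\sum_j\min(1,d/r_j)\min(r_j,d)\le C'\ep d,
$$
with absolute constants. So it defines a $(C'\ep,0)$-coupling.

For $b=\sin x$ we have $Tb=b$ and $J_Xb=b/2$. Hence
\begin{align*}
J_YTb-TJ_Xb&=\tfrac12J_Y(\cos x\;\partial_x\log p)\\
&=-\frac\ep2\sum_jr_j^{-2}J_X\bigl(\cos x\,\sin(x/r_j)\cos(z_j/r_j)\bigr)+O_n(\ep^2).
\end{align*}
The $n$ summands are orthogonal and their norms are bounded below by an absolute constant. Therefore $C(N)\ge c\sqrt N$ in \eqref{e:main}, and the theorem fails for $\RCD(K,\infty)$ spaces. Here each of the $n$ scales of collapse contributes an error of order $\ep$. Section \ref{s:trees} shows that, for fixed $N$, an average point sees boundedly many such scales.

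\section{Hamilton--Jacobi flow with restarts}\label{s:flow}

The goal of this section is to show that an atom on $X$, after a small perturbation in $D(\Delta)$, can be moved to $Y$ with an increase of energy of order $\ep$.

\begin{proposition}\label{p:flow}
Let $f$ be an $A$-atom at $(x_0,1)$, let $\mu_X(B_1(x_0))=1$, and let $0<\zeta<1$. There are $\tau>0$ and measurable families of Lipschitz functions $F_t\in D(\Delta_X)$ and $H_t\colon Y\to\R$, $0\le t<\tau$, such that
\begin{enumerate}
\item[(a)] $\|F_t-f\|_\infty+\Lip(F_t-f)+[F_t-f]\ls\zeta$;
\item[(b)] $|H_t(y)-F_t(x)|\ls\ep$ whenever $(x,y)\in S$ and $x\in B_A(x_0)$;
\item[(c)] the function $\sigma=\fint_0^\tau(\Gamma(H_t)-\Gamma(F_t))\,dt$ satisfies $\int_{B_A(x_0)\times Y}\sigma^+\le C_\zeta\ep$.
\end{enumerate}
\end{proposition}

The restarts use the following form of the Lewy--Stampacchia inequality, cf.\ \cite{GM}. In this section $\int_X$ refers to $\mu_X$.

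\begin{lemma}\label{l:obstacle}
Let $c>0$ and let $a\in D(\Delta_X)$ have bounded Laplacian. There is a function $\tilde a=\Pi_ca\le a$ in $D(\Delta_X)$ with
$$
-c\le\Delta\tilde a\le\max(\Delta a,-c),\qquad\Delta\tilde a=-c\ \text{ a.e.\ on }\{\tilde a<a\}.
$$
If $b\le a$ and $\Delta b\ge-c$, then $b\le\tilde a$.
\end{lemma}

\begin{proof}
Let $\tilde a$ minimize $\mathcal I(u)=\int_X(\frac12\Gamma(u)-cu)$ over $u\le a$. It exists by the Poincar\'e inequality. Put $g=(\Delta a+c)^+$. For every $u\in W^{1,2}$ we have
$$
\mathcal I(u)-\mathcal I(\min(u,a))\ge-\int_X(\Delta a+c)(u-a)^+ .
$$
So $\tilde a$ minimizes $\mathcal I(u)+\int_Xg(u-a)^+$ without constraint. The first variation gives
$$
\int_X\bigl(cv-\Gamma(\tilde a,v)\bigr)\le\int_{\{\tilde a=a\}}gv^+\,d\mu_X\qquad(v\in W^{1,2}),
$$
that is, $0\le\Delta\tilde a+c\le g\,1_{\{\tilde a=a\}}$.

For the last claim let $v=(b-\tilde a)^+$. It vanishes on $\{\tilde a=a\}$, so $\int_X\Gamma(v)=\int_Xv(\Delta\tilde a-\Delta b)\le0$. Thus $v$ is constant. It cannot be positive, because $\Delta\tilde a$ has mean zero.
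\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flow}]
\emph{Step 1: the construction.}
Put $f_0=(1-\zeta^2\Delta)^{-1}f$. By \eqref{e:interp} and the spectral theorem, $f_0$ satisfies (a) in place of $F_t$, and
$$
\Lip f_0+\|\Delta f_0\|_\infty+\|\nabla f_0\|+\|\nabla\Delta f_0\|\ls1,\qquad\Lip\Delta f_0\ls\zeta^{-1},\qquad\Delta^2f_0\in L^\infty .
$$
Let $\tau=c_*\zeta^2$, where $c_*$ is small in terms of $N$ and $A$. Choose $m$ with $2^{-m}\le\ep^2$, and put
$$
t_n=n2^{-m}\tau\quad(0\le n\le2^m),\qquad c_j=2^{j/3}\zeta\quad(0\le j\le m).
$$
The \emph{level} of $t_n$ is the least $j$ with $t_n\in2^{-j}\tau\Z$. Finally choose $0<\nu\le\ep^2$ so small that $\nu c_m\le1$ and $\nu(1+\mu_X(X))\|\Delta^2f_0\|_\infty\le1$.

We define $\phi_t=f_0+a_t$, starting from $a_0=0$. On each interval $[t_n,t_{n+1})$ we let
$$
\phi_t=-2\nu\log P_{\nu(t-t_n)}e^{-\phi_{t_n}/2\nu},\qquad\text{so that}\qquad\partial_t\phi=\nu\Delta\phi-\tfrac12\Gamma(\phi).
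$$
At a time $t_n\in(0,\tau)$ of level $j$ we \emph{restart}, setting $a_{t_n}=\Pi_{c_j}a_{t_n-}$.

By \eqref{e:BE}, $\Lip\phi_t\le e^{\nu}\Lip\phi_{t_n}$ on $[t_n,t_{n+1})$. By the chain rule, $\Delta\phi_t$ is bounded on this interval and continuous in $t$ with values in $L^2$. In the interior of the interval it lies in $W^{1,2}$ and is $C^1$ in $t$ with values in $L^2$.

Write $v=\Delta a_t$, and let $\beta$ be convex and nondecreasing with $\beta'$ Lipschitz. For $g=\beta'(v)$, Bochner's inequality \eqref{e:bochner} gives
$$
\int_Xg\,\partial_tv=-\int_X\Gamma(g,\partial_t\phi)\le-\nu\int_X\Gamma(g,\Delta\phi)+\int_Xg\bigl(\Gamma(\phi)-\Gamma(\phi,\Delta\phi)\bigr).
$$
Substitute $\Delta\phi=v+\Delta f_0$, use $\Gamma(g,v)\ge0$, and integrate by parts. Between restarts we obtain
\be\label{e:beta}
\frac d{dt}\int_X\beta(v)\le\int_X\beta(v)\Delta\phi+\int_X\beta'(v)\,\Sigma,
\ee
where $\Sigma=\Gamma(\phi)+|\nabla\phi||\nabla\Delta f_0|+\nu|\Delta^2f_0|$.

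\emph{Step 2: pointwise bounds.}
We prove by induction that $\Lip a_{t_n}\le\zeta$. Assume this at the earlier restarts. Then $\Lip\phi_t\ls1$ and $\Sigma\le C/\zeta$ for $t<t_n$. Apply \eqref{e:beta} to the time-dependent function $\beta(v)=((v-Ct/\zeta)^+)^2$. Its time derivative absorbs the term with $\Sigma$. By Gronwall's lemma, the inequality $v\le Ct/\zeta$ persists between restarts. It survives restarts by Lemma \ref{l:obstacle}. Hence
\be\label{e:upper}
\Delta a_t\le\zeta\qquad(t\le t_n).
\ee

Let $s_j$ be the last time of level at most $j$ in $[0,t_n]$. Then $|\Delta a_{s_j}|\le c_j$ and $t_n-s_j\le2^{-j}\tau$. We claim that
\be\label{e:barrier}
|a_t-a_{s_j}|\le C(t-s_j)\qquad(s_j\le t\le t_n).
\ee
Between restarts, $a_t-a_{s_j}$ solves the heat equation with diffusivity $\nu$ and bounded source $\nu\Delta\phi_{s_j}-\frac12\Gamma(\phi_t)$. So the bound propagates. Restarts in $(s_j,t_n]$ lower $a$ and have level greater than $j$. By the last claim of Lemma \ref{l:obstacle}, they keep $a$ above $a_{s_j}-C(t-s_j)$. This proves \eqref{e:barrier}.

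Now $a_{t_n}=\sum_{j=1}^m(a_{s_j}-a_{s_{j-1}})$. Applying \eqref{e:interp} to the $j$-th term with $r^2=2^{-j}\tau$, we get
$$
\Lip a_{t_n}\ls\sum_j(2^{-j}\tau)^{1/2}(1+c_j)\ls\sqrt\tau .
$$
This completes the induction if $c_*$ is small. The argument for \eqref{e:barrier} also shows that $|a_t|\ls\tau$ for all $t$, and that
\be\label{e:step}
|\phi_t-\phi_{t_n}|\ls\ep^2\qquad(t_n\le t<t_{n+1}).
\ee

\emph{Step 3: the size of the restarted sets.}
Since $\int_Xv=0$, for $c\ge0$ we may write
$$
E_c(t):=\int_X(v+c)^-=\int_X\max(v,-c).
$$
By Lemma \ref{l:obstacle}, restarts never increase $E_c$, and a restart of level at most $j$ makes $E_{c_j}$ zero. We have $\int_X|v|=2E_0$. Also $\int_X\Gamma(a_t)\le\|a_t\|_\infty\int_X|v|$, so $\int_X\Sigma\ls1+E_0$. Approximating $\beta(v)=\max(v,-c)$ in \eqref{e:beta} and using \eqref{e:upper}, we find, in the integrated sense,
\be\label{e:excess}
\frac{dE_c}{dt}\ls1+E_0+\int_Xv^-\min(v^-,c).
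\ee
For $c=0$ this gives $E_0\ls\tau$. Bounding the last integral by $cE_0$, we then get $E_{c_j}\ls(1+c_j)2^{-j}\tau$. For every $s\ge0$ one has
$$
s\min(s,c_m)\ls\zeta s+\sum_{j=0}^mc_j(s-c_j)^+ .
$$
Therefore
\be\label{e:square}
\int_Xv^-\min(v^-,c_m)\ls\tau+\tau\sum_jc_j(1+c_j)2^{-j}\ls\tau .
\ee
At the times $t_n$ we have $-c_m\le v\le\zeta$, and so $\|\Delta a_{t_n}\|\ls\sqrt\tau\le\zeta$.

Inserting \eqref{e:square} in \eqref{e:excess} improves the earlier bound to $E_{c_j}\ls2^{-j}\tau$. Let $Z_n=\{a_{t_n}<a_{t_n-}\}$. If $t_n$ has level $j$, then $\Delta a_{t_n}=-c_j$ on $Z_n$. Hence
$$
(c_j-c_{j-1})\,\mu_X(Z_n)\le E_{c_{j-1}}(t_n)\ls2^{-j}\tau .
$$
There are $2^{j-1}$ restarts of level $j$. So the counting function $\mathcal N=\sum_n1_{Z_n}$ satisfies
\be\label{e:count}
\int_X\mathcal N\ls\tau\sum_jc_j^{-1}\ls1 .
\ee

For $t_n\le t<t_{n+1}$ put $F_t=f_0+\chi a_{t_n}$, where $\chi$ is a cutoff equal to $1$ on $B_A(x_0)$. Then (a) holds.

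\emph{Step 4: transfer to $Y$.}
For $s<t$ and $x,x'\in X$ we have
\be\label{e:subsol}
\phi_t(x)\le\phi_s(x')+\frac{d(x,x')^2}{2(t-s)}+C\nu .
\ee
Indeed, let $h>0$. By \eqref{e:BE} and \eqref{e:upper}, $\psi=P_h\phi$ satisfies $\partial_t\psi+\frac12e^{-2h}(\lip\psi)^2\le C\nu$ everywhere between restarts, and it jumps down at restarts. Integrate along a geodesic and let $h\to0$.

Let $L\ls1$ bound all $\Lip\phi_t$. On $Y$ define
$$
g_n(y)=\min_{(x',y')\in S}\bigl(\phi_{t_n}(x')+L\,d(y,y')\bigr),\qquad H_t=\min_{t_n\le t}Q_{t-t_n}g_n .
$$
Here $Q_tg(y)=\min_{y'}(g(y')+d(y,y')^2/2t)$ is the Hopf--Lax semigroup. On $S$ we have $|g_n-\phi_{t_n}|\le2L\ep$. Together with \eqref{e:step}, this gives $H_t\le\phi_t+C\ep$ on $S$.

For the opposite inequality let $(x,y),(x',y')\in S$. On a geodesic from $x$ to $x'$ choose $x''$ with $d(x,x'')\le2\ep$ and $d(x'',x')\le d(y,y')$. For $t>t_n$, \eqref{e:subsol} gives
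$$
g_n(y')+\frac{d(y,y')^2}{2(t-t_n)}\ge\phi_t(x'')-C\ep\ge\phi_t(x)-C'\ep .
$$
Thus $|H_t-\phi_t|\ls\ep$ on $S$, and the same holds for left limits in $t$. With \eqref{e:step} this proves (b).

Between restarts $H_t$ evolves by $Q_t$. So $\frac12(\lip H_t)^2(y)\le-\partial_tH_t(y)$ for every $y$ and almost every $t$ \cite[Section 3]{AGS1}. Fix $(x,y)\in S$. The jump $H_{t_n-}(y)-H_{t_n}(y)$ is nonnegative, and it differs by $O(\ep)$ from the jump $\phi_{t_n-}(x)-\phi_{t_n}(x)$. The latter is zero unless $x\in Z_n$. The total decreases of $H_t(y)$ and $\phi_t(x)$ over $[0,\tau)$ also differ by $O(\ep)$. Subtracting the jumps from the total decrease, we get, for almost all $(x,y)$,
$$
\frac12\int_0^\tau\Gamma(H_t)\,dt\le\int_0^\tau\Bigl(\frac12\Gamma(\phi_t)-\nu\Delta\phi_t\Bigr)dt+C\ep(1+\mathcal N(x)).
$$
By \eqref{e:step} and $E_0\ls1$, we have $\|\nabla(\phi_t-\phi_{t_n})\|\ls\ep$ for $t_n\le t<t_{n+1}$. So replacing $\Gamma(\phi_t)$ by $\Gamma(F_t)$ costs $O(\ep)$ in $L^1(B_A(x_0))$. Now (c) follows from \eqref{e:count}.
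\end{proof}

\section{Comparison at a single scale}\label{s:single}

Here we restate Theorem \ref{t:main} in terms of a bilinear form and estimate this form on atoms. For $u\in D(\Delta_X)$ and $w\in D(\Delta_Y)$ put
$$
\cB(u,w)=\langle Tu,\Delta w\rangle_{L^2(Y)}-\langle\Delta u,T'w\rangle_{L^2(X)} .
$$
Exchanging $X$ and $Y$ only changes the sign of $\cB$. The form vanishes if $u$ or $w$ is constant, or if no point of $\supp u$ is related to a point of $\supp w$. Directly from the definitions,
\begin{gather}
\cB(u,w)=\int(u\Delta w-w\Delta u)+O\Bigl(\de\int|w\Delta u|\Bigr),\label{e:B}\\
\langle(JT-TJ)b,c\rangle_{L^2(Y)}=\cB(Jb,Jc)+O(\de\|b\|\|c\|).\label{e:resolvent}
\end{gather}

From now on $M\ge1$ is a number such that
\be\label{e:M}
|\cB(u,w)|\le M\ep r^{-3}[u]_r[w]_r\qquad\text{for all }u,w\text{ and }0<r\le1 ,
\ee
and we write $\om=M\ep$. Such an $M$ exists, because trivially
\be\label{e:trivial}
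|\cB(u,w)|\le C_Nr^{-2}[u]_r[w]_r .
\ee
Our aim is to replace $M$ by $C_N+M/2$. If both metrics are divided by $r\in[\ep,1]$, all our assumptions persist, with $\ep/r$ in place of $\ep$ and with the same $\de$ and $M$. They also persist if the measures are multiplied by a common factor.

By \eqref{e:resolvent}, \eqref{e:M} and Lemma \ref{l:sharp}, the function $u^*=JT(1-\Delta)u$ on $Y$ satisfies
\be\label{e:partner}
[u^*]\ls[u],\qquad\|u^*-u\|\ls\om[u].
\ee

In the rest of this section $(x_0,y_0)\in S$ and $\mu_X(B_1(x_0))=1$. Atoms are taken at $(x_0,1)$ or at $(y_0,1)$. We call $A$-atoms $f$ on $X$ and $f'$ on $Y$ \emph{matched} if $\|f'-f\|+\|\Delta f'-\Delta f\|\le A\om$.

\begin{lemma}\label{l:match}
Every $A$-atom on either space belongs to a matched pair of $A'$-atoms, where $A'$ depends only on $A$ and $N$.
\end{lemma}

\begin{proof}
Let $f$ be an atom on $X$. Put $b=(1-\Delta)f$ and $w=Jb^\sharp$. Then $w$, $\nabla w$ and $\Delta w=w-b^\sharp$ are bounded, and $\|\nabla\Delta w\|\ls1$. By \eqref{e:partner} and Lemma \ref{l:sharp}, $\|w-f\|+\|\Delta w-\Delta f\|\ls\om$. In particular $w$ and $\Delta w$ have $L^2$ norms $O(\om)$ outside $B_{A+3}(y_0)$. By Caccioppoli's inequality, so does $\nabla w$ outside $B_{A+4}(y_0)$. Take $f'=\chi w$, where $\chi$ is a cutoff equal to $1$ on $B_{A+5}(y_0)$.
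\end{proof}

By a \emph{pair} we mean a Lipschitz function $u\in D(\Delta_X)$ together with a function $u'\in D(\Delta_Y)$. We denote the pair by $u$ and write $\dot u=u'-u$. For pairs $u,w$ and a function $\chi$ on $Y$ with bounded Laplacian, put
$$
h(\chi;u,w)=\tfrac12\bigl(\cB(u,\chi w')+\cB(w,\chi u')-\cB(uw,\chi)\bigr).
$$
This is symmetric and bilinear in the pairs, and it vanishes if one of them is $(1,1)$. One may think of $h$ as the difference of the two metric tensors, tested against $\chi\,\nabla u\otimes\nabla w$.

\begin{lemma}\label{l:h}
Up to an error $O\bigl(\de\int|\chi|(|w'\Delta u|+|u'\Delta w|+|\Delta(uw)|)\bigr)$,
\begin{multline}\label{e:h}
h(\chi;u,w)=-\int\Bigl(\chi\bigl(\Gamma(u',w')-\Gamma(u,w)\bigr)+\dot u\,\Gamma(\chi,w')+\dot w\,\Gamma(\chi,u')\Bigr)\\
-\frac12\int\Bigl(\chi\dot u(\Delta w+\Delta w')+\chi\dot w(\Delta u+\Delta u')+\dot u\dot w\Delta\chi\Bigr).
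\end{multline}
Let $H\in W^{1,2}(Y)$, $W=H-u'$ and $I=H-u$. Then, with the same error,
\begin{multline}\label{e:eikonal}
h(\chi;u,u)=\int\chi\bigl(\Gamma(W)-\Gamma(H)+\Gamma(u)\bigr)-2\int I\bigl(\Gamma(\chi,u')+\chi\Delta u'\bigr)\\
+\int\Bigl(\chi\dot u(\Delta u'-\Delta u)-\tfrac12\dot u^2\Delta\chi\Bigr).
\end{multline}
\end{lemma}

\begin{proof}
By \eqref{e:B} and Green's formula on $Y$, the quantity $\cB(u,\psi)$ equals
$$
\int\bigl(\psi(\Delta u'-\Delta u)-\dot u\Delta\psi\bigr)
$$
up to the $\de$-error. Apply this to the three terms of $h$, using $u'w'$ as the counterpart of $uw$. Then \eqref{e:h} follows from the Leibniz rule and the identity $u'w'-uw=\dot uw'+\dot wu'-\dot u\dot w$. For \eqref{e:eikonal}, substitute $\Gamma(u')=\Gamma(H)-\Gamma(W)-2\Gamma(u',W)$, integrate the last term by parts, and note that $W+\dot u=I$.
\end{proof}

Let $(f,f')$ be a matched pair of $A$-atoms. Apply Proposition \ref{p:flow} to $f$, with $A+10$ in place of $A$, and put
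\be\label{e:FWI}
F_t'=f'+(F_t-f)^*,\qquad W_t=H_t-F'_t,\qquad I_t=H_t-F_t .
\ee
By \eqref{e:partner},
\be\label{e:Fbounds}
[F_t]+[F'_t]\ls1,\qquad\|\dot F_t\|\ls\om,\qquad\|\Delta F'_t-\Delta F_t\|\ls\om+\zeta .
\ee
We denote averages over $t\in[0,\tau)$ by a bar.

\begin{lemma}\label{l:oneside}
If $\om\le1$, then
\begin{gather}
\cB(f,f')\ge-C_\zeta\ep-C\om(\om+\zeta),\label{e:oneside}\\
\int_{B_A(x_0)\times Y}\bigl(\overline{\Gamma(W)}+|\sigma|\bigr)\le C_\zeta\,\om .\label{e:defect}
\end{gather}
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ on $B_{A+3}(y_0)$ and supported in $B_{A+5}(y_0)$. Then $\chi f'=f'$ and $\cB(f^2,\chi)=\cB(f^2,\chi-1)=0$, so $h(\chi;f,f)=\cB(f,f')$. The norms $[F_t-f]$, $[F_t^2-f^2]$ and $[\chi(F'_t-f')]$ are $O(\zeta)$. Hence \eqref{e:M} gives $h(\chi;F_t,F_t)=\cB(f,f')+O(\zeta\om)$. Now average \eqref{e:eikonal} over $t$, and use \eqref{e:Fbounds} and Proposition \ref{p:flow}(b). The result is
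$$
\cB(f,f')=\int\chi\bigl(\overline{\Gamma(W)}+\sigma^-\bigr)-\int\chi\sigma^++O\bigl(\ep+\om(\om+\zeta)\bigr).
$$
Both claims follow, since $\int\chi\sigma^+\le C_\zeta\ep$ and $|\cB(f,f')|\ls\om$.
\end{proof}

\begin{proposition}\label{p:single}
For every $\zeta>0$ and all $A$-atoms $u$ on $X$ and $w'$ on $Y$,
$$
|\cB(u,w')|\le(C_\zeta+\zeta M)\,\ep .
$$
\end{proposition}

\begin{proof}
It suffices to prove this with $C\zeta$ in place of $\zeta$, for $\zeta<1$.

Suppose first that $\om\le\zeta$. Apply \eqref{e:oneside}, and then apply it with $X$ and $Y$ exchanged. This gives $|\cB(f,f')|\le C_\zeta\ep+C\zeta\om$ for every matched pair. Complete the given atoms to matched pairs $(u,u')$ and $(w,w')$. Their sum is matched too. By polarization, $\cB(u,w')+\cB(w,u')$ satisfies a bound of the same form. By \eqref{e:B} and Green's formula on both spaces,
$$
\cB(u,w')-\cB(w,u')=\int\bigl(\dot w(\Delta u'-\Delta u)-\dot u(\Delta w'-\Delta w)\bigr)+O(\de)=O(\om^2+\de).
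$$
This settles the first case.

Now let $\om>\zeta$. There is $\ep_0=\ep_0(N,A,\zeta)>0$ such that $|\cB(u,w')|\le\zeta^2$ whenever $\ep\le\ep_0$. Indeed, consider a sequence of couplings and atoms with $\ep\to0$. Along a subsequence both spaces converge to the same pointed limit. The functions $u$ and $Tu$ converge uniformly to a common limit $u_\infty$, and $w'$ and $T'w'$ converge uniformly to a common limit $w_\infty$. The Laplacians of $u$ and $w'$ converge weakly. So $\cB(u,w')$ tends to $\langle u_\infty,\Delta w_\infty\rangle-\langle\Delta u_\infty,w_\infty\rangle=0$.

Thus $|\cB(u,w')|\le\zeta\om$ if $\ep\le\ep_0$. If $\ep>\ep_0$, then \eqref{e:trivial} gives $|\cB(u,w')|\ls\ep/\ep_0$.
\end{proof}

\section{Trees of flat cubes}\label{s:trees}

This section concerns the space $X$ alone, and we write $\mu=\mu_X$. Fix nested partitions of $X$ into \emph{cubes} \cite{HK}. A cube $Q$ of generation $j\ge0$ has radius $r_Q=12^{-j}$ and a center $x_Q$, and
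$$
B_{r_Q/3}(x_Q)\subset Q\subset B_{2r_Q}(x_Q).
$$
Cubes of different generations are regarded as distinct.

A \emph{chart of rank $n$} on a cube $R$ is a harmonic map $\Phi\colon B_{100r_R}(x_R)\to\R^n$, $0\le n\le N$, with the Lipschitz bound from (S2). Put
$$
e_\Phi=\sum_{i,j}|\Gamma(\Phi_i,\Phi_j)-\de_{ij}|+r_R^2|\nabla^2\Phi|^2 .
$$
The chart has \emph{quality $\vt$} if the average of $e_\Phi$ over its domain is at most $\vt^2$. Every cube has a chart of rank $0$ and of any quality.

\begin{definition}
A cube $Q\subset R$ is \emph{$\vt$-split} for $\Phi$ if $r_Q\le\vt r_R$ and $\fint_{B_s(x_Q)}e_\Phi\,d\mu\le\vt$ for all $s\in[r_Q,r_R]$. It is \emph{$\vt$-flat} if
$$
\bigl||\Phi(x)-\Phi(x')|-d(x,x')\bigr|\le\vt r_Q\qquad\text{for }x,x'\in B_{20r_Q}(x_Q).
$$
It is \emph{$\vt$-good} if it has both properties. A \emph{$\vt$-tree with top $R$} is either the singleton $\{R\}$ or a family of cubes that are $\vt$-good for one chart on $R$.
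\end{definition}

\begin{proposition}\label{p:corona}
For every $\vt>0$ there is $\Lambda=\Lambda(N,\vt)$ with the following property. For every cube $P$ and every $j_0$, the subcubes of $P$ of generation at most $j_0$ can be divided into $\vt$-trees whose tops are subcubes of $P$, with the sum of the measures of the tops at most $\Lambda\mu(P)$.
\end{proposition}

\begin{proof}
We begin with a claim. For every $\vt'>0$ there are $\vt''>0$ and $l$ with the following property. If $Q$ is $\vt''$-split but not $\vt$-flat for a chart of rank $n$, then $n<N$, and some subcube of $Q$ at most $l$ generations below $Q$ has a chart of rank $n+1$ and quality $\vt'$.

Suppose not. Take counterexamples $Q_i$ with $\vt''=1/i$ and $l=i$, and rescale them to radius $1$. By (S1) the spaces subconverge to $\R^n\times Z$. Since the cubes are not flat, $Z$ is not a point, and so $n<N$. Let $z$ be an interior point of a geodesic in $Z$, within distance $1/10$ of the base point. By the splitting theorem, every tangent cone at $(0,z)$ has a factor $\R^{n+1}$. If $l_i\to\infty$ slowly enough, we can choose subcubes $l_i$ generations below $Q_i$ whose rescalings subconverge to such a cone. This contradicts (S2), and the claim follows.

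Put $\vt_{N+1}=\vt$. For $n=N,\dots,0$ choose a small $\vt_n\le\vt$ that can serve as $\vt''$ for $\vt'=\vt_{n+1}$. In the rest of the proof, constants depend on $N$ and $\vt$.

Define the \emph{cost} of a cube as the least possible sum of measures of tops, over all divisions of its subcubes of generation at most $j_0$ into trees. Let $\Lambda$ be the largest ratio of cost to measure. It is finite, since one may use singletons. Let $\Lambda_n$ be the largest such ratio among cubes with a chart of rank $n$ and quality $\vt_n$, or $0$ if there are none. Then $\Lambda_0=\Lambda$ and $\Lambda_{N+1}=0$.

Let $R$ have such a chart. Call $Q\subset R$ a \emph{stopping cube} if it is maximal among the cubes with $r_Q\le\vt_nr_R$ that are not both $\vt_n$-split and $\vt$-flat. Make each cube with $r_Q>\vt_nr_R$ a singleton. The remaining cubes that are not subcubes of stopping cubes form one tree. The tops used so far have total measure at most $C\mu(R)$.

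On a stopping cube that is not $\vt_n$-split, the maximal function of $e_\Phi$ is at least $c_N\vt_n$. By the weak $L^1$ inequality, these cubes have total measure at most $C_N\vt_n\mu(R)\le\mu(R)/2$. Each of them costs at most $\Lambda\mu(Q)$.

Any other stopping cube $Q$ contains a cube $Q'$ given by the claim, and $\mu(Q')\ge c\mu(Q)$. Using singletons above the generation of $Q'$, we see that $Q$ costs at most $(C+\Lambda-c(\Lambda-\Lambda_{n+1}))\mu(Q)$. Adding up the costs gives
$$
\Lambda-\Lambda_n\ge\tfrac c2(\Lambda-\Lambda_{n+1})-C\qquad(0\le n\le N).
$$
Iterating, we get $0=\Lambda-\Lambda_0\ge(c/2)^{N+1}\Lambda-C'$. This bounds $\Lambda$ independently of $j_0$ and $X$.
\end{proof}

Let $Q$ be a good cube. To work in the \emph{units of $Q$} means to divide distances by $r_Q$, to divide measures by $\mu(Q)$, and to replace $\Phi$ by $(\Phi-\Phi(x_Q))/r_Q$. We then write $B_s=B_s(x_Q)$. Let $G$ be a smooth function with compact support in $\{|\xi|<4\}\subset\R^n$. If $\vt<1/4$, flatness shows that
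\be\label{e:g}
g=G(\Phi)\,1_{B_5}
\ee
is an atom, with a constant controlled by $\|G\|_{C^3}$.

\begin{lemma}\label{l:flat}
For every $\eta>0$ there are $\vt\in(0,1/100)$ and $A$ such that the following holds for every $\vt$-good cube $Q$, in the units of $Q$.

1. For every $3$-atom $u$ at $(x_Q,1)$ there is $g$ of the form \eqref{e:g} with $\|G\|_{C^3}\le A$, $[u-g]\le\eta$ and $\|\nabla\Delta(u-g)\|\le C_N$.

2. Let $n\ge1$. For a Lipschitz function $u\in D(\Delta)$, let $\theta(u)\in\R^n$ minimize $\|\nabla(u-\theta\cdot\Phi)\|_{L^2(B_{10})}$. Then $|\theta(u)|\le C_N\Lip u$, and $z=u-\theta(u)\cdot\Phi$ satisfies
$$
\|\nabla z\|_{L^2(B_{10})}\le C_N\bigl(\|\Delta z\|_{L^2(B_{20})}+\|\nabla^2z\|_{L^2(B_{20})}\bigr).
$$
\end{lemma}

\begin{proof}
We argue along sequences with $\vt\to0$. By (S1) and flatness, the spaces subconverge to $\R^n$ with a multiple of Lebesgue measure, and $\Phi$ converges to the identity.

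1. The atoms subconverge uniformly to a function $u_\infty$ supported in $\{|\xi|\le3\}$. Their Laplacians are bounded in $W^{1,2}$, so they converge to $\Delta u_\infty$ strongly in $L^2$. Moreover $\|u_\infty\|_{W^{3,2}(\R^n)}\le C_N$. Let $G$ be a mollification of $u_\infty$ with $[u_\infty-G]<\eta/2$. We have $\Delta g=\sum G_{ij}(\Phi)\Gamma(\Phi_i,\Phi_j)$, where subscripts of $G$ denote derivatives. So $g\to G$ and $\Delta g\to\Delta G$ strongly. Since $\nabla^2\Phi\to0$ in $L^2(B_{20})$, we also have $\limsup\|\nabla\Delta g\|\le C_N\|\nabla^3G\|\le C'_N$. Thus no sequence of counterexamples with $\vt\to0$ and $A\to\infty$ exists.

2. The bound on $\theta$ holds because the Gram matrix of $\nabla\Phi$ on $B_{10}$ is close to $\mu(B_{10})$ times the identity. If the second bound fails, we get a sequence with $\|\nabla z\|_{L^2(B_{10})}=1$ and with $\Delta z,\nabla^2z\to0$ in $L^2(B_{20})$. By the Poincar\'e inequality, $|\nabla z|$ subconverges in $L^2(B_{20})$ to a positive constant. After subtracting constants, $z$ subconverges strongly in $W^{1,2}(B_{15})$. The limit is a harmonic function whose gradient has constant positive length, so it is affine and nonconstant. But its gradient is orthogonal in $L^2(B_{10})$ to all constant vectors. This is a contradiction.
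\end{proof}

\begin{lemma}\label{l:bessel}
Let $\eta\le1$. For $Q$ in some family of cubes, let $\psi_Q$ be supported in $B_{10r_Q}(x_Q)$ and satisfy
$$
\int_X\psi_Q\,d\mu=0,\qquad\|\psi_Q\|\le\eta\,\mu(Q)^{1/2},\qquad r_Q\|\nabla\psi_Q\|\le\mu(Q)^{1/2}.
$$
Then $\|\sum c_Q\psi_Q\|^2\le C_N\eta\sum c_Q^2\mu(Q)$. Dually, $\sum\langle e,\psi_Q\rangle^2/\mu(Q)\le C_N\eta\|e\|^2$ for all $e\in L^2(X)$.
\end{lemma}

\begin{proof}
Let $\Psi_j$ and $b_j^2$ be the parts of $\sum c_Q\psi_Q$ and $\sum c_Q^2\mu(Q)$ that come from generation $j$. By bounded overlap, $\|\Psi_j\|\ls\eta b_j$ and $\|\nabla\Psi_j\|\ls12^jb_j$. By the Poincar\'e inequality, $|\langle\Psi_j,u\rangle|\ls12^{-j}b_j\|\nabla u\|$. Hence
$$
|\langle\Psi_i,\Psi_j\rangle|\ls\min(\eta^2,12^{-|i-j|})\,b_ib_j\le\eta\,12^{-|i-j|/2}b_ib_j .
$$
Summing over $i$ and $j$ proves the lemma.
\end{proof}

\section{A Korn-type estimate}\label{s:korn}

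We now show that the errors at all the scales of one tree add up to no more than the error at its top. The idea is as follows. On a good cube, the quantity to be estimated is a divergence of the tensor $h$. Formula \eqref{e:eikonal} identifies the value of $h$ in the direction of a Hamilton--Jacobi solution with a derivative of the function $I=O(\ep)$. Finitely many directions determine $h$, and Lemma \ref{l:bessel} then sums the contributions of $I$ over all scales.

For each cube $Q$ fix a point $y_Q$ related to $x_Q$. We keep writing $\mu=\mu_X$, and we assume that $\vt$ is as in Lemma \ref{l:flat}.

\begin{proposition}\label{p:korn}
Let $\cT$ be a $\vt$-tree with top $R$ whose cubes have radii at least $\ep$. For $Q\in\cT$ let $g_Q$ be an $A$-atom at $(x_Q,r_Q)$ supported in $B_{5r_Q}(x_Q)$. Unless $\cT=\{R\}$, assume that $g_Q$ has the form \eqref{e:g} in the units of $Q$, with $\|G\|_{C^3}\le A$. Let $w\in D(\Delta_Y)$ satisfy $|\nabla w|+|\Delta w|+|\nabla\Delta w|\le1$ on $B_{100r_R}(y_R)$. Put
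$$
\alpha_Q=r_Q^2\,|\cB(g_Q,w)|/\mu(Q).
$$
Then for every $\zeta>0$,
$$
\sum_{Q\in\cT}\alpha_Q^2\,\mu(Q)\le(C_\zeta+\zeta M^2)\,\ep^2\mu(R).
$$
\end{proposition}

\begin{proof}
\emph{Step 1: reductions.}
If the metrics and $w$ are divided by the same number, then so are $\ep$ and $\alpha_Q$. So we may assume that $r_R=1$ and $\mu(B_1(x_R))=1$. It suffices to prove the estimate for small $\zeta$, with $C\zeta$ in place of $\zeta$.

In $\cB(g_Q,w)$ we may replace $w$ by $\chi\cdot(w-w(y_Q))$, where $\chi$ is a cutoff equal to $1$ on $B_{10r_Q}(y_Q)$. This function is $r_Q$ times an atom at $(y_Q,r_Q)$. So \eqref{e:trivial}, \eqref{e:M} and Proposition \ref{p:single}, applied at the scale $r_Q$, give
\be\label{e:apriori}
\alpha_Q\ls r_Q,\qquad\alpha_Q\ls\om,\qquad\alpha_Q\ls(C_\zeta+\zeta M)\ep .
\ee
The first bound handles the generations with $r_Q\le\zeta\om$. The third handles the $O(\log(1/\zeta))$ generations with $r_Q\ge\zeta$ or $\zeta\om<r_Q\le\om/\zeta$. In particular it handles singletons. It remains to treat the cubes with
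\be\label{e:range}
\om/\zeta<r_Q<\zeta .
\ee
So we may assume that $\om\le1$. If the chart has rank $0$, then each $g_Q$ is constant and $\alpha_Q=0$. So let its rank be $n\ge1$.

Multiply $\Phi-\Phi(x_R)$ by a cutoff equal to $1$ on $B_{50}(x_R)$, and keep the notation $\Phi$ for the result. By Lemma \ref{l:match} we obtain matched pairs $(\Phi_i,\Phi'_i)$. In the same way, let $f'$ be an atom equal to $w-w(y_R)$ on $B_{50}(y_R)$, and complete it to a matched pair $(f,f')$. Then $\cB(g_Q,w)=\cB(g_Q,f')$.

Let $\xi$ range over the vectors $e_i+e_j\in\R^n$ with $i\le j$. The matrices $\xi\otimes\xi$ form a basis of the symmetric matrices. Apply the construction \eqref{e:FWI} to each pair $(\xi\cdot\Phi,\xi\cdot\Phi')$, with a small constant $\zeta_0=\zeta_0(N)$ in place of $\zeta$. This gives pairs $F^\xi_t$ and functions $W^\xi_t$, $I^\xi_t$, $\sigma^\xi$, all with the same $\tau$. We call $\Phi_i$, $f$ and $F_t^\xi$ the \emph{basic pairs}.

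\emph{Step 2: notation on one cube.}
Fix $Q$ satisfying \eqref{e:range} and pass to the units of $Q$. Replace each basic pair $(u,u')$ by $(u-u(x_Q),u'-u(x_Q))/r_Q$, and divide $W$ and $I$ by $r_Q$. Write $B'_s=B_s(y_Q)$. In these units $\om$ becomes $\om_Q=\om/r_Q<\zeta$, and both $\ep$ and $|I|$ are $O(\om_Q)$ over $B_{20}$. The functions $\Phi$, $f$, $F_t^\xi$, $\Phi'$, $f'$ have Lipschitz constants $O(1)$, and $\Phi$, $f$, $\Phi'$, $f'$ have Laplacians of size $O(1)$.

Summing over the basic pairs at time $t$, define
$$
p_t=\sum\bigl(\|\Delta u\|+\|\nabla^2u\|+\|\Delta u'\|+\|\nabla^2u'\|\bigr),\qquad q_t=\sum\|\dot u\| .
$$
Here the norms are taken over $B_{20}$, $B_{20}'$ or $B_{20}\times Y$, as appropriate. Let $p$ and $q$ be the root mean squares of $p_t$ and $q_t$ in $t$. Put
$$
E=(\om_Q+q)(\om_Q+p+q)+\de,\qquad D=\sum_\xi\int_{B_{20}\times Y}\bigl(\overline{\Gamma(W^\xi)}+|\sigma^\xi|\bigr).
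$$
Call $Q$ \emph{tame} if $p+q$ is less than a small constant depending on $N$. Write $g=g_Q=G(\Phi)1_{B_5}$ and
$$
\psi_{ij}=\Gamma(G_i(\Phi),\Phi_j)\,1_{B_5}.
$$
In Steps 3--5 we show that a tame cube satisfies
\be\label{e:local}
|\cB(g,f')|\ls E+D+\sum_{\xi,i,j}\overline{|\langle T'I^\xi,\psi_{ij}\rangle|}.
\ee

\emph{Step 3: the form $h$ behaves like a tensor.}
The maps $\Phi$ and $\Phi'$ are Lipschitz, and $q$ and $\om_Q$ are small. Hence $|\dot\Phi|\le1/4$ on $S\cap(B_{10}\times Y)$. By flatness, $G(\Phi')$ and $G_i(\Phi')$ vanish on $B'_9\setminus B'_5$. We extend them by zero outside $B'_5$. Their gradients and Laplacians are $O(1)$.

Let $\chi$ be any function supported in $B'_6$ with $|\chi|+|\nabla\chi|+|\Delta\chi|\ls1$. For a basic pair $u$ consider the pair
$$
z=u-\theta(u)\cdot\Phi-\text{const},
$$
where the constant gives its $X$-component mean zero on $B_{10}$. By Lemma \ref{l:flat} and the Poincar\'e inequality, $z$, $\nabla z$ and $\Delta z$ are $O(p_t)$ in $L^2(B_{10})$. So $z'$ and $\Delta z'$ are $O(p_t+q_t)$ in $L^2(B_8')$. By Caccioppoli's inequality,
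\be\label{e:zprime}
\|\nabla z'\|_{L^2(B'_6)}+[\chi z']\ls p_t+q_t .
\ee

Let $v$ be another basic pair. Let $\chi_0$ be a cutoff on $X$ that equals $1$ on $B_7$ and is supported in $B_{10}$. Since $z$ and $v$ are bounded and Lipschitz on $B_{10}$, we have
$$
[\chi_0z]+[\chi_0zv]\ls p_t,\qquad[\chi_0v]+[\chi v']\ls1+p_t+q_t .
$$
The factor $\chi_0$ can be inserted in the first argument of each of the three terms of $h(\chi;z,v)$. So \eqref{e:M} gives $|h(\chi;z,v)|\ls\om_Q(p_t+q_t)(1+p_t+q_t)$. The average of this over $t$ is $O(E)$. Put $h_{jk}(\chi)=h(\chi;\Phi_j,\Phi_k)$. Then for basic pairs $u$ and $v$,
\be\label{e:tensor}
\overline{h(\chi;u,v)}=\sum_{j,k}\overline{\theta_j(u)\theta_k(v)}\;h_{jk}(\chi)+O(E).
\ee

We also need the following estimate for $u,v\in\{\Phi_1,\dots,\Phi_n,f\}$:
\be\label{e:strong}
\|\Gamma(u',v')-\Gamma(u,v)\|_{L^2(B_7\times Y)}\ls\om_Q+p+q .
\ee
By the Poincar\'e inequality, each of the two functions is within $O(p)$ of a constant in $L^2$. Let $\chi$ be a cutoff equal to $1$ on $B'_1$ and supported in $B'_6$. Then $|h(\chi;u,v)|\ls\om_Q$ by \eqref{e:M}. So \eqref{e:h} gives $\int\chi(\Gamma(u',v')-\Gamma(u,v))=O(\om_Q+q)$. This compares the two constants and proves \eqref{e:strong}.

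\emph{Step 4: the chain rule.}
In this step we sum over repeated indices. The second integral in \eqref{e:h} is $O(qp+q^2)$. Therefore
\begin{multline*}
h(G_i(\Phi');f,\Phi_i)=-\int G_i(\Phi')\Gamma(f',\Phi'_i)+\int G_i(\Phi')\Gamma(f,\Phi_i)\\
-\int\dot f\,G_{ij}(\Phi')\Gamma(\Phi'_i,\Phi'_j)-\int\dot\Phi_i\,G_{ij}(\Phi')\Gamma(f',\Phi'_j)+O(E).
\end{multline*}
The first term on the right equals $\int G(\Phi')\Delta f'=\int g\Delta f'+O(E)$. By Taylor's formula, the second equals
$$
-\int g\Delta f+\int\dot\Phi_j\,G_{ij}(\Phi')\Gamma(f,\Phi_i)+O(E).
$$
By \eqref{e:strong}, the last integral here cancels the fourth term up to $O(E)$. Again by \eqref{e:strong}, the third term equals $-\int\dot f\Delta g+O(E)$. So the sum is
$$
\int\bigl(g(\Delta f'-\Delta f)-\dot f\Delta g\bigr)+O(E)=\cB(g,f')+O(E).
$$
With \eqref{e:tensor} this gives
\be\label{e:chain}
|\cB(g,f')|\ls E+\max_{i,j,k}|h_{jk}(G_i(\Phi'))| .
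\ee

\emph{Step 5: the Hamilton--Jacobi directions.}
Fix $i$ and let $\chi=G_i(\Phi')$. By Proposition \ref{p:flow}(a) and Lemma \ref{l:flat}, $\theta(F^\xi_t)$ is within $C_N\zeta_0$ of $\xi$. We choose $\zeta_0$ so small that the matrices $\overline{\theta(F^\xi)\otimes\theta(F^\xi)}$ still form a basis, with uniformly bounded dual basis. Then \eqref{e:tensor} gives
$$
\max_{j,k}|h_{jk}(\chi)|\ls E+\sum_\xi\bigl|\overline{h(\chi;F^\xi,F^\xi)}\bigr| .
$$
Write $F=F^\xi_t$ and $I=I_t^\xi$. Averaging \eqref{e:eikonal} over $t$, we get
$$
\overline{h(\chi;F,F)}=-2\,\overline{\int I\,\Gamma(\chi,F')}+O(E+D).
$$
By \eqref{e:zprime} and \eqref{e:strong}, $\Gamma(\chi,F')$ differs from $\sum_j\theta_j(F)\psi_{ij}$ by $O(\om_Q+p+q+p_t+q_t)$ in $L^2$. Since $|I|\ls\om_Q$, this difference contributes $O(E)$. Also $\int I\psi_{ij}=\langle T'I,\psi_{ij}\rangle+O(\de)$. Together with \eqref{e:chain}, this proves \eqref{e:local}.

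\emph{Step 6: summation.}
Return to the units of Step 1, and add the index $Q$ to the numbers $p$, $q$, $E$, $D$ and to the functions $\psi_{ij}$. Inequality \eqref{e:local} becomes
$$
\alpha_Q\ls r_Q(E_Q+D_Q)+b_Q,\qquad b_Q=\mu(Q)^{-1}\sum_{\xi,i,j}\overline{|\langle T'I^\xi,\psi_{ij,Q}\rangle|}.
$$
Since $\alpha_Q\ls\om$, a tame cube satisfies $\alpha_Q^2\ls\om r_Q(E_Q+D_Q)+b_Q^2$. Any other cube satisfies $\alpha_Q^2\ls\om^2(p_Q^2+q_Q^2)$.

Sum over the cubes of one radius $r$. By bounded overlap, \eqref{e:hess}, \eqref{e:Fbounds} and \eqref{e:defect},
$$
\sum p_Q^2\mu(Q)\ls r^2,\qquad\sum q_Q^2\mu(Q)\ls(\om/r)^2,\qquad\sum D_Q\mu(Q)\ls\om .
$$
Hence the terms other than $b_Q^2$ contribute $O(\om^2(r+\om/r))$ to $\sum\alpha_Q^2\mu(Q)$. Over the range \eqref{e:range} these contributions add up to $O(\zeta\om^2)$.

Finally, $\psi_{ij,Q}$ has mean zero because $\Phi_j$ is harmonic. It is bounded, and $r_Q\|\nabla\psi_{ij,Q}\|\ls\mu(Q)^{1/2}$ because $Q$ is split. Its support lies in $B_{10}(x_R)$, where $|T'I^\xi_t|\ls\ep$. Lemma \ref{l:bessel}, applied for each $t$, gives $\sum b_Q^2\mu(Q)\ls\ep^2$. The proposition follows.
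\end{proof}

\section{Stability of resolvents and eigenvalues}\label{s:proof}

It remains to assemble the estimates. We first show that \eqref{e:M} improves itself.

\begin{proposition}\label{p:improve}
If \eqref{e:M} holds, then $|\cB(u,w)|\le(C_N+M/2)\,\ep\,[u][w]$ for all $u\in D(\Delta_X)$ and $w\in D(\Delta_Y)$.
\end{proposition}

\begin{proof}
Let $[u]=[w]=1$. Write $u^0=P_{s^2}u$ and $u^1=u-u^0$, and define $w^0$ and $w^1$ in the same way. Then
$$
\cB(u,w)=\cB(u,w^0)+\cB(u^0,w^1)+\cB(u^1,w^1).
$$
Since $[u^1]_s,[w^1]_s\le C_Ns^2$, the last term is at most $C_NsM\ep$ in absolute value. Fix $s=s(N)$ so that this is at most $M\ep/6$. By the symmetry between $X$ and $Y$, it now suffices to show that, for every $\eta\in(0,1)$,
\be\label{e:goal}
|\cB(u,w^0)|\le\bigl(C(N,\eta)+C_N\sqrt\eta\,M\bigr)\ep .
\ee

We decompose $u$ into atoms. Let $r_j=12^{-j}$, and let $j_0$ be the last index with $r_{j_0}\ge\ep$. Put $U_j=(1-P_{r_j^2})^2$ for $j\ge0$, and $U_{-1}=1$. Then
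$$
u=\sum_{j=0}^{j_0}u_j+U_{j_0}u,\qquad u_j=(U_{j-1}-U_j)u .
$$
By the spectral theorem, $u_j=r_j^2P_{r_j^2/2}b_j$ with $\sum\|b_j\|^2\le C_N$. Multiply $u_j$ by a partition of unity made of atoms supported in the balls $B_{3r_j}(x_Q)$, where $Q$ runs over generation $j$. By \eqref{e:localsup} we obtain
$$
u=\sum_Qc_Qr_Q^2u_Q+U_{j_0}u,\qquad\sum_Qc_Q^2\mu(Q)\le C_N .
$$
Here $Q$ runs over the generations $0,\dots,j_0$, and $u_Q$ is a $3$-atom at $(x_Q,r_Q)$.

The remainder $v=U_{j_0}u$ satisfies $\ep^{-2}\|v\|+\ep^{-1}\|\nabla v\|+\|\Delta v\|\le C_N$. Let $w^\sharp\in W^{1,2}(X)$ be given by Lemma \ref{l:sharp} for $w^0$, with $X$ and $Y$ exchanged. Then
$$
|\cB(v,w^0)|\le|\langle Tv,\Delta w^0\rangle|+|\langle\Delta v,T'w^0-w^\sharp\rangle|+|\langle\nabla v,\nabla w^\sharp\rangle|\le C_N\ep .
$$

Take $\vt$ and $A$ from Lemma \ref{l:flat}. Apply Proposition \ref{p:corona} to each cube $P$ of generation $0$. If $Q$ is the top of a singleton tree, let $g_Q=u_Q$. Otherwise let $g_Q$ be the approximation of $u_Q$ from Lemma \ref{l:flat}. Lemma \ref{l:bessel} applies to a fixed multiple of the functions $r_Q^2\Delta(u_Q-g_Q)$. So the function
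$$
e=\sum_Qc_Qr_Q^2(u_Q-g_Q)
$$
satisfies $\|\Delta e\|\le C_N\sqrt\eta$. Summing over generations, we also get $\|e\|\le C_N\eta$. By \eqref{e:M},
$$
|\cB(e,w^0)|\le C_N\sqrt\eta\,M\ep .
$$
Note that this constant does not involve $\Lambda$ or $A$.

Let $L_P$ be the supremum of $|\nabla w^0|+|\Delta w^0|+|\nabla\Delta w^0|$ on $B_{110}(y_P)$. By \eqref{e:localsup}, $\sum_PL_P^2\mu(P)\le C_N$. Apply Proposition \ref{p:korn} to each tree in $P$, with $w^0/L_P$ in place of $w$. By the Cauchy--Schwarz inequality and Proposition \ref{p:corona},
$$
\Bigl|\sum_Qc_Qr_Q^2\,\cB(g_Q,w^0)\Bigr|^2\le C_N\sum_Q\frac{r_Q^4\,\cB(g_Q,w^0)^2}{\mu(Q)}\le C_N'\Lambda\,(C_\zeta+\zeta M^2)\,\ep^2 .
$$
Taking $\zeta=\eta/\Lambda$ proves \eqref{e:goal}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:main}]
Divide the metrics by $\rho$, and then replace $\ep$ by $\max(\ep,\de)$. We may assume that $0<\ep\le1$: the estimate is trivial for $\ep>1$, and for $\ep=0$ it follows by taking a limit.

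Let $M$ be the least number $M\ge1$ for which \eqref{e:M} holds. For $r\in[\ep,1]$, apply Proposition \ref{p:improve} to the spaces rescaled by $1/r$. For $r<\ep$, use \eqref{e:trivial}. It follows that \eqref{e:M} holds with $C_N+M/2$ in place of $M$. Hence $M\le2C_N$. Now \eqref{e:main} follows from \eqref{e:resolvent}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:eigen}]
Rescale so that $\ell_k(X)=1$, that is, $\la_k(X)+\kappa=1$. Put $\eta=\de+\ep$. We must show that $\ell_k(Y)\ge1-C\eta$, and we may assume that $\eta$ is small.

Let $u$ be a unit vector in the span of the first $k$ eigenfunctions of $X$. Then $\nabla u$ and $\nabla Ju$ have norm at most $1$. By Lemma \ref{l:sharp} and Theorem \ref{t:main}, $\|Tu\|^2=1+O(\eta)$ and
$$
\langle JTu,Tu\rangle=\langle TJu,Tu\rangle+O(\eta)=\langle Ju,u\rangle+O(\eta)\ge(1+\la_k(X))^{-1}-C\eta .
$$
By the min-max principle, $(1+\la_k(Y))^{-1}\ge(1+\la_k(X))^{-1}-C\eta$. Hence $\la_k(Y)+\kappa\le1+C\eta$, as required.
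\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c:functions}]
For the first claim rescale so that $t=1$. On both spaces $e^\Delta=\psi(J)$, where $\psi\in C_c^\infty(\R)$ equals $e^{1-1/x}$ on $(0,1]$. By Duhamel's formula, $\|e^{i\xi J}T-Te^{i\xi J}\|\le|\xi|\,\|JT-TJ\|$ for real $\xi$. Integrate this against the Fourier transform of $\psi$ and apply Theorem \ref{t:main}.

For the second claim rescale so that $\la+\kappa=1$. By Theorem \ref{t:main},
$$
\bigl\|\bigl(J-(1+\la)^{-1}\bigr)Tu\bigr\|\le C(\de+\ep).
$$
On the range of $1-\Pi$, the operator $|J-(1+\la)^{-1}|$ is at least $s/6$. The claim follows.
\end{proof}

\end{document}
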